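# Finiteness of the Brauer–Manin set for Fermat curves and other CM curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brauer–Manin set of a curve of genus at least 2 over **Q** is finite if its Jacobian has complex multiplication and all its endomorphisms are defined over a cyclotomic field. The same holds for all curves of genus at least 2 on such abelian varieties, and for all curves $ax^n+by^n=cz^n$ with $n\ge4$. We make no assumption on the Mordell–Weil rank or the Tate–Shafarevich group.

## 1. Introduction

In 1999, Scharaschkin [14] asked whether the Brauer–Manin obstruction accounts for every failure of the Hasse principle on a curve. Let $C/\mathbf Q$ be a smooth, projective, geometrically irreducible curve of genus at least 2, and let $B(C)$ be the image of its Brauer–Manin set in $\prod_p C(\mathbf Q_p)$. Stoll [17] conjectured that $B(C)=C(\mathbf Q)$. In view of Faltings's theorem, the conjecture predicts that $B(C)$ is *finite*, and this is already an open problem.

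Stoll proved his conjecture when the Jacobian has a non-zero quotient with finite Mordell–Weil group and no divisible elements in its Tate–Shafarevich group. Over function fields much more is known [12, 2]. Over **Q**, Chabauty's method shows that the projection of $B(C)$ to a single $C(\mathbf Q_p)$ is finite if the $p$-Selmer rank is less than the genus. Betts and Stix [1] prove this for the smaller set cut out by all finite étale covers, with no condition on the rank. Such results do not bound a subset of an infinite product. To our knowledge, every published proof that a non-empty $B(C)$ is finite uses a quotient of rank zero.

We solve the finiteness problem, in any rank, for the following class. Call an abelian variety $A/\mathbf Q$ *of cyclotomic type* if there is an integer $n\ge3$ such that the Frobenius endomorphism of $A$ modulo $q$ has square $-q$ for all good primes $q\equiv-1\bmod n$. The class is closed under products and quotients. By Lemma 2.3, it contains the CM abelian varieties whose endomorphisms are defined over an abelian extension of **Q**, and the Jacobians of the twisted Fermat curves $ax^n+by^n=cz^n$ with $abc\neq0$.

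**Theorem 1.** *Suppose that the Jacobian of $C$ is of cyclotomic type or, more generally, that $C$ has a morphism to an abelian variety of cyclotomic type that is birational onto its image. Then $B(C)$ is finite.*

The second case includes, for instance, the normalization of every curve of genus at least 2 on a product of CM elliptic curves over **Q**. We do not show that all points of $B(C)$ are rational, so Stoll's conjecture remains open for $C$ itself. It does follow for deep enough covers of $C$.

**Corollary.** *Let $C$ be as in Theorem 1, and suppose it is embedded in its Jacobian $J$ by means of a rational point. Let $C_m$ be the inverse image of $C$ under multiplication by $m$. Then $B(C_m)=C_m(\mathbf Q)$ for all sufficiently divisible $m$.*

Both results come from a finiteness form of the adelic Mordell–Lang problem [17, Question 3.12]. Write $\widehat S(A)=\varprojlim_m \operatorname{Sel}^{(m)}(\mathbf Q,A)$. This group contains the profinite completion of $A(\mathbf Q)$.

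**Theorem 2.** *Let $A$ be of cyclotomic type. Let $X\subset A$ be a closed subvariety over **Q** such that $X\cap(X-\tau)$ is finite for all but finitely many torsion points $\tau\in A(\overline{\mathbf Q})$. Let $N$ be a positive integer divisible by the bad primes of $A$. Then only finitely many elements of $\widehat S(A)$ reduce into $X(\mathbf F_q)$ for all primes $q\nmid N$.*

Besides classical results, we use two analytic theorems from preprints of 2026, which we do not reprove.

**(A)** (Hughes [4, Theorem 3].) *There is an absolute constant $B$ with the following property. Put $w=(\log x)^B$, and let $\Lambda_w(m)$ be $\prod_{p\le w}p/(p-1)$ if $m$ has no prime factor up to $w$, and $0$ otherwise. Then, uniformly for multiplicative $f$ with $|f|\le1$,*
$$\sum_{q\le x\text{ prime}}f(q+1)\log q=\sum_{m\le x}\Lambda_w(m)f(m+1)+O\big(x(\log x)^{-1/4}\big).$$

**(B)** (Liu [7, Theorem 17.1]; also Cureton and Thorner, see [3].) *There is an absolute $\eta>0$ such that no Dedekind zeta function vanishes for $\operatorname{Re}s>1-\eta$.*

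Both extend work of OpenAI. Statement (B) is a weak form of the generalized Riemann hypothesis.

Poonen's heuristic argument [11] for Scharaschkin's question uses the primes for which $\#A(\mathbf F_q)$ is smooth, and treats $X(\mathbf F_q)$ as a random set. We use the same primes, but replace randomness by a comparison of two points. If two elements of $\widehat S(A)$ are close, their difference has small order modulo many primes $q\equiv-1\bmod n$. If both lie on $X$, they are then congruent to algebraic points of small degree, and Kummer theory shows that this can rarely happen.

## 2. Abelian varieties of cyclotomic type

We write $G_K$ for the absolute Galois group of a number field $K$, and $d_K$ for the absolute value of its discriminant. Let $\chi$ be the cyclotomic character, put $F=\mathbf Q(\zeta_n)$, and let $g=\dim A$. By the Chebotarev density theorem, $A$ is of cyclotomic type for $n$ if and only if
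$$\sigma^2=-\chi(\sigma)\qquad\text{for all }\sigma\in G_{\mathbf Q}\text{ inverting }\zeta_n \tag{2.1}$$
on every Tate module $T_\ell A$. In this case $A(\mathbf F_q)$ is annihilated by $q+1$ for all good $q\equiv-1\bmod n$. Applying (2.1) to $\sigma$ and $\sigma\rho$, we find
$$\sigma^{-1}\rho\sigma=\chi(\rho)\rho^{-1}\qquad\text{for }\rho\in G_F. \tag{2.2}$$
The left side preserves products and the right side reverses them. So $G_F$ acts on the torsion of $A$ through an abelian group.

**2.3. Lemma.** *Condition (2.1) holds if $A$ has complex multiplication and all its endomorphisms are defined over $F$. It also holds if $A$ is the Jacobian of a twisted Fermat curve of degree $n$.*

**Proof.** Let $\iota$ be complex conjugation, and let $\dagger$ be the Rosati involution of a polarization over **Q**. It suffices to find a commutative algebra $R\subset\operatorname{End}^0(A_{\overline{\mathbf Q}})$ such that $G_F$ acts on each $T_\ell A$ through $R\otimes\mathbf Q_\ell$, and $\iota\alpha\iota=\alpha^\dagger$ for $\alpha\in R$. Indeed, the Weil pairing then gives $(\iota\rho)^2=\rho^\dagger\rho=\chi(\rho)=-\chi(\iota\rho)$ for $\rho\in G_F$.

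In the first case, take for $R$ the center of $\operatorname{End}^0(A_{\overline{\mathbf Q}})$. As $A$ has complex multiplication, $R$ is the full commutant of the endomorphisms in $\operatorname{End}H_1(A(\mathbf C),\mathbf Q)$. So $G_F$ acts through $R\otimes\mathbf Q_\ell$, and the complex structure $I$ lies in $R\otimes\mathbf R$. Let $R_0$ be the subalgebra of $R$ on which $\iota\alpha\iota=\alpha^\dagger$. We have $\iota I\iota=-I=I^\dagger$, so $I\in R_0\otimes\mathbf R$. A linear map commuting with $R_0$ therefore lies in $\operatorname{End}^0(A_{\overline{\mathbf Q}})$, and so commutes with $R$. The double commutant theorem gives $R_0=R$.

In the second case, the group $\mu_n^3/\mu_n$ acts on the curve over $F$, and the complex homology is a sum of distinct characters of this group. The image $R$ of the group algebra is therefore its own commutant. For the canonical polarization, both $\iota$ and $\dagger$ act on the group by inversion. ∎

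From now on, $A$ satisfies (2.1).

**2.4. Lemma.** *Let $\ell$ be a good prime, and let $\rho$ be an element of an inertia group at $\ell$ that topologically generates its tame quotient. Then $\rho^{2r}-\chi(\rho)^r$ is invertible on $A[\ell]$ for $1\le r<\ell-1$.*

**Proof.** By Raynaud [13, Corollaire 3.4.4], each eigenvalue of $\rho$ on $A[\ell]$ has the form $\psi^{\sum a_i\ell^i}$, with $0\le i<f$ and $a_i\in\{0,1\}$. Here $\psi$ is the value at $\rho$ of a fundamental character of some level $f$. It has order $\ell^f-1$, and $\chi(\rho)=\psi^{\sum\ell^i}$. The integer $r\sum(2a_i-1)\ell^i$ is non-zero and less than $\ell^f-1$ in absolute value, so it is not divisible by $\ell^f-1$. ∎

We recall some facts on $\widehat S=\widehat S(A)$ from [17, §§2, 3]. It is a profinite group with torsion subgroup $A(\mathbf Q)_{\rm tors}$, and it injects into $\prod_qA(\mathbf Q_q)$. An element $P$ has components $P^{(m)}\in H^1(\mathbf Q,A[m])$, and reductions $\bar P_q\in A(\mathbf F_q)$ at the good primes. At a good prime $q\nmid m$ the class $P^{(m)}$ is unramified, and its localization is the Kummer class of $\bar P_q\in A(\mathbf F_q)/mA(\mathbf F_q)$.

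## 3. Inert primes

Divisibility of a point modulo $q$ is a condition on Frobenius in a Kummer field, as in the work of Lang and Trotter [6] on primitive points. Our primes are inert in $F/(F\cap\mathbf R)$, and Frobenius inverts the relevant roots of unity. Moree and Stevenhagen [10, §3] treat this situation for the group of norm 1 elements of order $q+1$. We need an analogue for $A$ that is uniform in the base field.

**3.1. Lemma.** *Let $L/E$ be a Galois extension of number fields with group $G$, and let $D\subset G$ be a union of conjugacy classes of elements of order 2. If $\log d_L\le x^{\eta/2}$, then the number of unramified primes of $E$ of norm at most $x$ with Frobenius in $D$ is $O(x\,\#D/\#G)$.*

**Proof.** For a subfield $K$ of $L$ we have
$$\sum_{\mathfrak a}\Lambda_K(\mathfrak a)e^{-N\mathfrak a/x}=-\frac1{2\pi i}\int_{(2)}\frac{\zeta_K'}{\zeta_K}(s)\Gamma(s)x^s\,ds.$$
Move the line of integration to $\operatorname{Re}s=1-\eta/2$. By (B) and [5, Lemmas 5.4 and 5.6], the logarithmic derivative is $O(\log d_K+[K:\mathbf Q]\log(|s|+2))$ on this line. Minkowski's bound gives $[K:\mathbf Q]=O(\log 3d_K)$. Hence the sum is $O(x)$, and $K$ has $O(x)$ primes of norm at most $x$.

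Take for $K$ the fixed field of $\sigma\in D$, and let $Z$ be the centralizer of $\sigma$. A prime of $E$ with Frobenius conjugate to $\sigma$ lies below $\#Z/2$ primes of $L$ with Frobenius equal to $\sigma$. These give $\#Z/2$ distinct primes of $K$ of the same norm as the prime of $E$. So the class of $\sigma$ contributes $O(x/\#Z)$. Now sum over the classes. ∎

To apply the lemma we use Hensel's bound for the different, in the form
$$\log d_L\le[L:\mathbf Q]\sum_{p\mid d_L}\log\big(p\,[L:\mathbf Q]\big). \tag{3.2}$$
Fix $d\ge1$, and let $N$ be divisible by the bad primes and by all primes up to $\max(n,d+1)$. In the next statement, $c$ and the implied constant depend only on $A$, $n$, $d$ and $N$.

**3.3. Proposition.** *Let $M>1$ be squarefree and coprime to $N$. Let $E$ be a number field with ramification indices at most $d$ at the primes dividing $M$. Let $\xi\in H^1(E,A[M])$ have order $m$ and be unramified outside $NM$. If $x\ge(M\log3d_E)^c$, then there are*
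$$O\!\left(\frac{[E:\mathbf Q]\,x}{m\,\varphi(M)}\right)$$
*primes $q\le x$ with $q\nmid N$ and $q\equiv-1\bmod nM$ for which $\xi$ vanishes under some embedding $E\to\mathbf Q_q$.*

**Proof.** Put $K=E(\zeta_{nM},A[M])$, and represent $\xi$ by a cocycle. Its restriction to $G_K$ is a homomorphism onto a $G_E$-submodule $T$ of $A[M]$. The kernel defines a Galois extension $L/E$, unramified outside $NM$. Let $G$ be its group, and let $D$ be the set of elements of order 2 in $G$ that invert $\zeta_{nM}$.

If $\sigma\in G$ inverts $\zeta_{nM}$, then $\sigma^2$ is trivial on $K$ by (2.1). So $\sigma\in D$ if and only if $\xi(\sigma^2)=0$. A prime $q$ as in the statement lies below a prime of $E$ of norm $q$ at which $\xi$ is a coboundary. Its Frobenius $\sigma$ satisfies $\xi(\sigma^2)\in(\sigma^2-1)A[M]=0$, so it lies in $D$.

We have $[L:E]\le nM^{4g^2+2g+1}$. By (3.2), the condition of Lemma 3.1 holds for a suitable $c$. It remains to show that $\#D/\#G\le[E:\mathbf Q]/(m\varphi(M))$.

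At most a fraction $[E:\mathbf Q]/\varphi(M)$ of $G$ inverts $\zeta_{nM}$. For such an element $\sigma$ and for $\gamma\in\operatorname{Gal}(L/K)$, we have
$$\xi\big((\gamma\sigma)^2\big)=\xi(\sigma^2)+(1+\sigma)\xi(\gamma). \tag{3.4}$$
So at most a fraction $1/\#(1+\sigma)T$ of the coset of $\sigma$ lies in $D$. We are done if the $\ell$-part $T[\ell]$ satisfies $(1+\sigma)T[\ell]\ne0$ for each prime $\ell\mid m$.

We first show that $T[\ell]\ne0$. The group $H=\operatorname{Gal}(K/EF)$ is abelian, and $A[\ell]^H$ is stable under $\sigma$. If this module is non-zero, then (2.2) shows that $\chi\bmod\ell$ is trivial on $H$, so $\zeta_\ell\in EF$. This is impossible, as the ramification indices of $EF$ at $\ell$ are at most $d<\ell-1$. Thus $A[\ell]^H=0$.

An $\ell$-group acting on a non-zero finite $\mathbf F_\ell$-vector space has a non-zero fixed vector. So the prime-to-$\ell$ part of $H$ has no invariants in $A[\ell]$ either, and inflation-restriction gives $H^1(H,A[\ell])=0$. As $\ell\nmid[EF:E]$, the non-zero $\ell$-part of $\xi$ stays non-zero over $K$. Hence $T[\ell]\ne0$.

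Now suppose that $\sigma=-1$ on $T[\ell]$. Then (2.2) gives $\rho^2=\chi(\rho)$ on $T[\ell]$ for all $\rho\in G_{EF}$. But the inertia element of Lemma 2.4 has an $r$-th power in $G_{EF}$ for some $1\le r\le d$. This contradicts that lemma. ∎

For a fixed point we also need a qualitative statement that allows bad primes $\ell$. It is a version for inert primes of [17, Lemmas 3.4 and 3.8].

**3.5. Lemma.** *Let $P\in\widehat S$ have infinite order, and let $\varepsilon>0$. There is a multiple $Q$ of $n$ such that the primes $q\equiv-1\bmod Q$ with $\bar P_q=0$ have upper density at most $\varepsilon/\varphi(Q)$.*

**Proof.** The torsion subgroup of $\widehat S$ is finite, so for some $\ell$ the image of $P$ in $H^1(\mathbf Q,T_\ell A)$ has infinite order. Represent it by a cocycle $\xi$. Put $K=F(A[\ell^\infty])$ and $T=\xi(G_K)$. This is a closed $G_{\mathbf Q}$-submodule of $T_\ell A$.

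Suppose that $T=0$. Then $\xi|_{G_F}$ factors through the abelian group $\operatorname{Gal}(K/F)$, so $(\rho_0-1)\xi(\rho)=(\rho-1)\xi(\rho_0)$ for all $\rho,\rho_0\in G_F$. Take for $\rho_0$ a Frobenius element at a good prime not above $\ell$. Then $\rho_0-1$ is invertible over $\mathbf Q_\ell$. So the class of $\xi$ is torsion over $F$, and hence over **Q**. This contradiction shows that $T\ne0$.

Let $\Sigma_j$ be the set of elements of $G_{\mathbf Q}$ inverting $\zeta_{n\ell^j}$, and put $\Sigma=\bigcap_j\Sigma_j$. Each of these cosets carries a Haar probability measure. We claim that $(1+\sigma)T\ne0$ for $\sigma\in\Sigma$. Otherwise, (2.2) gives $\rho^2=\chi(\rho)$ on $T$ for all $\rho\in G_F$. Then $\operatorname{Frob}_p^2-p$ fails to be an isogeny for almost all $p\equiv1\bmod n$. By Chebotarev's theorem, $\rho^2-\chi(\rho)$ is singular on $A[\ell']$ for all $\rho\in G_F$ and all primes $\ell'$. This contradicts Lemma 2.4.

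So $(1+\sigma)T$ is infinite. Identity (3.4), with $\gamma\in G_K$, now shows that $\xi(\sigma^2)=0$ defines a null set in $\Sigma$. Choose $i$ such that the condition $\xi(\sigma^2)\in\ell^iT_\ell A$ defines a subset of $\Sigma$ of measure at most $\varepsilon$. The condition factors through a finite quotient of $G_{\mathbf Q}$. For large $j\ge i$, the cosets $\Sigma_j$ and $\Sigma$ have the same image in this quotient, so the bound also holds in $\Sigma_j$.

Put $Q=n\ell^j$. If $q\equiv-1\bmod Q$ is good and $\bar P_q=0$, then its Frobenius elements $\sigma\in\Sigma_j$ satisfy $\xi(\sigma^2)\in(\sigma^2-1)T_\ell A=(q+1)T_\ell A$. Chebotarev's theorem finishes the proof. ∎

## 4. Differences of small order

Let $X$ be as in Theorem 2. It contains no translate of a non-zero abelian subvariety. Let $\Gamma$ be the group of points of $A(\overline{\mathbf Q})$ having a positive multiple in $A(\mathbf Q)$. By the Mordell–Lang theorem for division points (Faltings, Raynaud and Hindry; see [9]), the set $X\cap\Gamma$ is finite.

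Put $Y_\tau=X\cap(X-\tau)$. We fix an integer $e\ge1$ that annihilates every torsion point $\tau$ for which $Y_\tau$ is infinite, and every torsion point that is a difference of two points of $X\cap\Gamma$. For a torsion point $\tau$ with $e\tau\ne0$, the set $Y_\tau$ is then finite and disjoint from $\Gamma$. It may be empty.

Let $\hat h$ be the Néron–Tate height of a symmetric ample class over **Q**. From here on, $c$ denotes constants depending only on $A$, $n$, $X$ and $N$, not always the same.

**4.1. Lemma.** *There is an integer $d$ such that the following holds once $N$ is sufficiently divisible. Let $\tau$ be a torsion point of order $k\nmid e$.*

*(a) The set $Y_\tau$ has at most $d$ points. For $z\in Y_\tau$ and $E=\mathbf Q(\tau,z)$, we have $\hat h(z)\le c$, $[E:\mathbf Q(\tau)]\le d$ and $\log d_E\le k^c$.*

*(b) There is a positive integer $R_\tau$ with $\log R_\tau\le k^c$ such that, for $q\nmid NR_\tau$ and any embedding $\mathbf Q(\tau)\to\mathbf Q_q$, every $\bar z\in X(\mathbf F_q)$ with $\bar z+\bar\tau\in X(\mathbf F_q)$ lifts to $Y_\tau(\mathbf Q_q)$.*

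**Proof.** The difference map $\Delta:X\times X\to A$ is proper, with fibre $Y_\tau$ over $\tau$. It is finite over the open set $U$ of points with finite fibre. By noetherian induction, $U$ is a finite union of locally closed affine subvarieties $V$ for which $W=\Delta^{-1}(V)_{\rm red}$ is finite étale over $V$. Let $d\ge1$ bound the degrees. For sufficiently divisible $N$, these data spread out over $\mathbf Z[1/N]$: each $V$ is locally closed and affine, and $W$ is finite étale over $V$ with the same points as $\Delta^{-1}(V)$.

Suppose that $\tau\in V$. Torsion points have bounded height, and a morphism increases heights at most linearly. So the affine coordinates of $\tau$ on $V$ have bounded height. The coordinates on $W$ are integral over those on $V$, so the points above $\tau$ have bounded height as well. This gives $\hat h(z)\le c$.

Let $R_\tau$ be the product of the norms of the denominator ideals of the coordinates of $\tau$. Then $\log R_\tau=O([\mathbf Q(\tau):\mathbf Q])=O(k^{2g})$. Away from $NR_\tau$, the point $\tau$ is integral on $V$, and the fibre of $W$ above it is finite étale. So (b) follows from Hensel's lemma. Finally, $E$ has degree at most $dk^{2g}$ and is unramified outside $NkR_\tau$, so (3.2) bounds its discriminant. ∎

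Replacing $N$ by a multiple only strengthens Theorem 2. We assume from now on that $N$ satisfies the requirements of both Lemma 4.1 and Proposition 3.3.

**4.2. Lemma.** *Let $\tau$, $k$, $z$ and $E$ be as in Lemma 4.1. If the Kummer class of $z$ in $H^1(E,A[m])$ is the restriction of a class in $H^1(\mathbf Q,A[m])$, then $m\le k^c$.*

**Proof.** As $z\notin\Gamma$, there is $\gamma\in G_{\mathbf Q}$ for which $\gamma z-z$ has infinite order. Otherwise $[E:\mathbf Q]z$ would differ from the trace of $z$ by a torsion point. Over $E'=E\cdot\gamma E$, the Kummer classes of $z$ and $\gamma z$ are restrictions of one and the same class. So $\gamma z-z=mu$ for some $u\in A(E')$ of infinite order, and $\hat h(u)=O(m^{-2})$.

By Masser [8], there is a constant $\kappa$ such that a point of infinite order and degree $D$ has height $\gg D^{-\kappa}$. As $[E':\mathbf Q]\le(dk^{2g})^2$, the lemma follows. ∎

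Let $\mathcal X\subset\widehat S$ be the set of elements that reduce into $X(\mathbf F_q)$ for all $q\nmid N$.

**4.3. Proposition.** *There are integers $s_0>h\ge2$ such that the following holds uniformly for $y>N$, $x\ge y^{s_0}$ and $P,P'\in\mathcal X$. There are $O(x/y)$ primes $q\le x$ satisfying both of these conditions:*

*(i) $q+1$ is divisible by $n$ and by more than $h$ primes in $(y,y^2]$;*

*(ii) the order of $\bar P'_q-\bar P_q$ is at most $y^2$ and does not divide $e$.*

**Proof.** Let $q$ be such a prime, and let $k$ be the order in (ii). By (i) we have $q>y^2$, so $\bar P'_q-\bar P_q$ lifts to a point $\tau\in A(\mathbf Q_q)$ of order $k$. There are at most $y^{4g+2}$ points of order at most $y^2$ in $A(\overline{\mathbf Q})$. We discard the $O(y^c)$ primes dividing one of the corresponding integers $R_\tau$.

For the remaining primes, Lemma 4.1 provides a point $z\in Y_\tau$ and an embedding of $E=\mathbf Q(\tau,z)$ in $\mathbf Q_q$ under which $z$ reduces to $\bar P_q$. As $k$ has at most one prime factor exceeding $y$, there is a product $M$ of $h$ distinct primes in $(y,y^2]$ that divides $q+1$ and is coprime to $k$.

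Let $\xi\in H^1(E,A[M])$ be the Kummer class of $z$ minus the restriction of $P^{(M)}$. It is unramified outside $NM$, and it vanishes under our embedding. Lemma 4.2, applied to the product of the primes $\ell\mid M$ at which $\xi$ has trivial $\ell$-part, shows that $\xi$ has order at least $M/k^c$. The field $\mathbf Q(\tau)$ is unramified at the primes dividing $M$, so $E$ has ramification indices at most $d$ there.

Once $s_0$ is large in terms of $h$, Proposition 3.3 applies. It shows that each triple $(\tau,z,M)$ accounts for $O(xy^c/(M\varphi(M)))$ primes. We have
$$\sum_M\frac1{M\varphi(M)}\le\Big(\sum_{\ell>y}\frac1{\ell(\ell-1)}\Big)^h\le(2/y)^h.$$
The total is therefore $O(y^{c_1}+2^hxy^{c_1-h})$, with $c_1$ independent of $h$. Choose $h\ge c_1+1$, and then choose $s_0$. ∎

## 5. The Brauer–Manin set

We now produce more primes than Proposition 4.3 allows. Fix an integer $s\ge s_0$ so large that Proposition 3.3 applies to $E=\mathbf Q$ and $M\le y^2$ whenever $x\ge y^s$. Put $x=y^{s+3/4}$, and let $I_y$ be the set of primes in $(y,y^{1+1/(4s)}]$. By Mertens's theorem, $\sum_{\ell\in I_y}1/\ell$ tends to $\lambda=\log(1+1/(4s))$.

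**5.1. Lemma.** *Fix $Q\ge1$ and $b\in\{0,1\}$. Partition $I_y$ into sets $\mathcal A$ and $\mathcal B$ with sums of reciprocals $\alpha$ and $\beta$. Consider the primes $q\le x$ for which $q+1$ is divisible by $Q$, by exactly $s-b$ primes of $\mathcal A$, and by exactly $b$ primes of $\mathcal B$. As $y\to\infty$, their number is at least*
$$\Big(\frac{\alpha^{s-b}\beta^b}{(s-b)!}+o(1)\Big)\frac{x}{\varphi(Q)\log x},$$
*uniformly in the partition.*

**Proof.** We detect the conditions by multiplicative functions, as in [4, Corollary 11] and [15, §2.3]. The conditions on the numbers $\omega_{\mathcal A}$ and $\omega_{\mathcal B}$ of prime divisors are Fourier coefficients of $u^{\omega_{\mathcal A}}v^{\omega_{\mathcal B}}$ on $|u|=|v|=1$. The indicator of $Q\mid m$ is $\prod_{p^a\|Q}(1-1_{p^a\nmid m})$, a signed sum of at most $Q$ multiplicative functions. By (A), the sum of $\log q$ over our primes equals
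$$\sum_r\ \sum_{j\le(x+1)/(Qr)}\Lambda_w(Qrj-1)+o(x).$$
Here $r$ ranges over the products of $s$ distinct primes of the prescribed kind. Note that $Qj<y$, so $Qj$ has no prime factor in $I_y$.

The range of $j$ has length at least $y^{1/2}/Q$, whereas $w$ is a power of $\log x$. A prime $p\le w$ excludes one residue class of $j$ if $p\nmid Q$, and none otherwise. By the fundamental lemma of sieve theory, the inner sum is $(1+o(1))x/(\varphi(Q)r)$. The sum of $1/r$ is $\alpha^{s-b}\beta^b/(s-b)!+O(1/y)$. Dividing by $\log x$ gives the result. ∎

**Proof of Theorem 2.** Suppose that $\mathcal X$ is infinite, and let $y_0$ be a large constant. The groups $\operatorname{Sel}^{(\ell)}$ and the torsion subgroup of $\widehat S$ are finite. So there are $P,P'\in\mathcal X$ whose difference $t=P'-P$ has infinite order and satisfies $t^{(\ell)}=0$ for all primes $\ell\le y_0^2$.

For $y\ge y_0$, let $\mathcal B$ consist of the $\ell\in I_y$ with $t^{(\ell)}\ne0$, and let $\mathcal A$ be its complement. Then $\beta=\beta(y)$ is a step function with $\beta(y_0)=0$ and upward jumps of size at most $1/y_0$. So either $\lambda/3\le\beta(y)\le\lambda/2$ for some $y\ge y_0$, or $\beta(y)<\lambda/3$ for all $y\ge y_0$. For these values of $y$ we have $\alpha\ge\lambda/3$. Put $c_0=(\lambda/3)^s/s!$.

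Let $q$ be a prime counted in Lemma 5.1, for some multiple $Q$ of $n$. If $\ell\in\mathcal A$ divides $q+1$, it does so exactly once. As $q+1$ annihilates $A(\mathbf F_q)$ and $\bar t_q\in\ell A(\mathbf F_q)$, the order of $\bar t_q$ is coprime to $\ell$. This order is therefore at most $(x+1)/y^{s-1}\le y^2$. Proposition 4.3 now gives
$$e\,\bar t_q=0\quad\text{for all but }O(x/y)\text{ of these primes }q. \tag{5.2}$$

In the first case, take $b=1$ and $Q=n$. Lemma 5.1 yields at least $c_0x/(2\varphi(n)\log x)$ primes $q$, each with $\ell\mid q+1$ for some $\ell\in\mathcal B$. If $e\,\bar t_q=0$, then $\bar t_q\in\ell A(\mathbf F_q)$, since $\ell>e$. So the non-zero class $t^{(\ell)}$ vanishes over $\mathbf Q_q$. By Proposition 3.3 with $E=\mathbf Q$ and $M=m=\ell$, this happens for $O(\sum_{\ell>y}x/\ell^2)=O(x/y)$ primes.

Together with (5.2), we obtain $x/\log x=O(x/y)$. None of the constants or thresholds used here depends on $P$, $P'$ or $y_0$. As $\log x=O(\log y)$, this is a contradiction if $y_0$ was chosen large enough.

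In the second case, take $b=0$, and let $Q$ be given by Lemma 3.5 for the element $et$ and $\varepsilon=c_0/2$. Keep $t$ and $Q$ fixed, and let $y$ tend to infinity. By Lemma 5.1 and (5.2), at least $(c_0+o(1))x/(\varphi(Q)\log x)$ primes $q\le x$ satisfy $q\equiv-1\bmod Q$ and $e\,\bar t_q=0$. This contradicts the choice of $Q$. ∎

**Proof of Theorem 1.** Let $J$ be the Jacobian of $C$, and let $K_C$ be its canonical class. The morphism $C\to J$ given by $z\mapsto(\deg K_C)z-K_C$ is birational onto its image, because $C\times C\to J$ has finite fibres away from $0$. So in either case we have a morphism $f:C\to A$ that is birational onto its image $X$, with $A$ of cyclotomic type. As $X$ is a curve of geometric genus at least 2, its stabilizer is finite, and Theorem 2 applies to it.

Brauer–Manin sets are functorial, and that of an abelian variety maps into $\widehat S$ [17, §§6, 7]. Hence $f(B(C))$ is finite. It remains to show that $f$ has finite fibres on $B(C)$.

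The classes $[z'-z]$ of the pairs of geometric points with $f(z)=f(z')$ form a finite subscheme $Z\subset J$. Let $a,a'\in B(C)$ satisfy $f(a)=f(a')$. The Brauer–Manin set of $C\times C$ is the product of those of its factors [16, Theorem C]. So $[a'-a]$ lies in $\widehat S(J)$, and all its $p$-adic components lie in $Z$. By [17, Theorem 3.11], an element of $\widehat S(J)$ with this property lies in the finite set $Z(\mathbf Q)$. As $a$ and $[a'-a]$ determine $a'$, the fibres are finite. ∎

**Proof of the Corollary.** By Theorem 1, $B(C)$ is a finite subset of the profinite group $\widehat S(J)$. For sufficiently divisible $m$, it therefore meets $m\widehat S(J)$ only in $0$. A point $P\in B(C_m)$ lies in $\widehat S(J)$, and $mP$ lies in $B(C)$. So $mP=0$. All torsion elements of $\widehat S(J)$ are rational points, and we conclude that $P\in C_m(\mathbf Q)$. ∎
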